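\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amscd,stmaryrd,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
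\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Big Cohen-Macaulay test ideals via $R^+$]{Big Cohen-Macaulay test ideals in mixed characteristic via the absolute integral closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(R,\m)$ be a complete local domain of mixed characteristic and dimension $d$. We prove that $H^d_\m(R^+)\to H^d_\m(B)$ is injective for every big Cohen-Macaulay $R^+$-algebra $B$. Hence the test ideals of Ma and Schwede do not depend on $B$, which need be neither perfectoid nor large. This is the mixed characteristic form of Smith's theorem on the plus closure of parameter ideals. As applications, complete $\bQ$-Gorenstein splinters are BCM-regular, and in finite type over a complete DVR a single alteration computes the test ideal without any perturbation.
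\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In characteristic $p>0$, two theorems allow one to measure the singularities of a complete local domain $R$ by its absolute integral closure $R^+$. Hochster and Huneke proved that $R^+$ is big Cohen-Macaulay \cite{HH}, and Smith proved that it computes the tight closure of parameter ideals \cite{Smi}.

In mixed characteristic, Ma and Schwede \cite{MS} attached to each big Cohen-Macaulay (BCM) $R^+$-algebra $B$ a test submodule $\tau_B(\omega_R)$ and test ideals $\tau_B(R,\Delta)$. Their Theorem A says that these are independent of $B$ provided that $B$ is \emph{perfectoid and sufficiently large}. Such a $B$ is produced by dominating an infinite family of algebras. Bhatt later proved that the $p$-adic completion $\wh{R^+}$ is big Cohen-Macaulay, and he asked for an analog of Smith's theorem \cite[Remark 5.5]{Bha}. Write $\tau_+$ for the test ideals defined by $\wh{R^+}$. Our main result removes both hypotheses from the theorem of Ma and Schwede.

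\begin{thmA}[Theorem \ref{thm.main}]
Let $(R,\m)$ be a complete local domain of mixed characteristic $(0,p)$ and dimension $d$, and let $B$ be any big Cohen-Macaulay $R^+$-algebra. Then
\[
H^d_\m(R^+)\longrightarrow H^d_\m(B)
\]
is injective. In particular $\tau_B(\omega_R)=\tau_+(\omega_R)$. If $R$ is normal, $\Delta\ge0$ and $K_R+\Delta$ is $\bQ$-Cartier, then $\tau_B(R,\Delta)=\tau_+(R,\Delta)$.
\end{thmA}

The residue field is arbitrary. The $R^+$-algebra structure cannot be omitted, as one sees by taking $B=R$ for a Cohen-Macaulay ring that is not pseudo-rational.

The closest earlier result is due to Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite[Theorem B]{BMP24}. For completed local rings of schemes of finite type over a DVR, they identify $\tau_B(R,\Delta)$, for large perfectoid $B$, with a \emph{perturbed} ideal $\tau_+(R,\Delta+\eps G)$. Whether the perturbation is needed remained open; see also \cite[Section 3]{OPTWX}.

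In terms of closure operations, Theorem A gives the analog of Smith's theorem.

\begin{thmB}[Corollary \ref{cor.smith}]
With $R$ and $B$ as above, let $I$ be generated by a system of parameters and let $z\in R^+$. Let $v$ be a real valuation that is nonnegative on $R^+$ and positive on $\m$. The following are equivalent.
\begin{enumerate}
\item $z\in IR^+$.
\item $z\in IB$.
\item There are $c_j\in R^+$ with $c_jz\in IR^+$ and $v(c_j)\to0$.
\end{enumerate}
In particular the full extended plus closure \cite{Hei} of $I$ equals $IR^+\cap R$.
\end{thmB}

Next we extend \cite[Theorem C]{MS} to all $B$, and identify the resulting class of singularities. Recall that a domain is a \emph{splinter} if it is a direct summand of each of its finite extensions.

\begin{thmC}[Corollary \ref{cor.perturb}]
With $(R,\Delta)$ and $B$ as in Theorem A, and $0\ne g\in R$, we have $\tau_B(R,\Delta)=\tau_B(R,\Delta+\eps\Div g)$ for $0<\eps\ll1$. If $R$ is normal and $\bQ$-Gorenstein, then $R$ is a splinter if and only if it is perfectoid BCM-regular.
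\end{thmC}

Finally, for schemes of finite type over a complete DVR, we answer the motivating question of \cite[Section 1.2]{BMP24}. There it was answered up to perturbation.

\begin{thmD}[Theorem \ref{thm.alt}]
Let $X$ be normal, integral, flat and of finite type over a complete DVR of mixed characteristic. Let $\Delta\geq0$ with $K_X+\Delta$ $\bQ$-Cartier. For every sufficiently large normal alteration $f:Y\to X$, the sheaf
\[
\Tr\big(f_*\cO_Y(K_Y-f^*(K_X+\Delta))\big)
\]
equals the test ideal $\tau(\cO_X,\Delta)$ of \cite{BMP24}. If $X$ is $\bQ$-Gorenstein, its splinter locus is open.
\end{thmD}

The outline of our proof is that of Smith and of Huneke and Lyubeznik \cite{Smi,HL}: reduce to a module of finite length by localization, and then kill it using Frobenius. A class $\eta\in H^d_\m(R^+)$ annihilated by every $p^\eps$ has well-defined Frobenius iterates $F^e\eta$. The difficulty is that these need not come from one finite extension of $R$. We observe that $F^e\eta=\varpi\eta_e$, where $\varpi$ is a fixed power of $p$ and all the $\eta_e$ are fixed by one open subgroup of the Galois group. Our key technical result, Theorem \ref{thm.key}, shows that such multiples of invariant classes do come from one finite extension. It also shows that a class annihilated by every $g^\eps$, for some $g\neq0$, is annihilated by every $p^\eps$.

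Passing to alterations and then returning to $R^+$ is an idea from \cite{Bha,BMP24}, and our Galois cohomology computations follow Tate, Faltings and Scholze (see \cite[Sections 4 and 5]{Sch13}). To apply them over a power series ring we use the substitution $x\mapsto x+ps$, which turns regular generic fibers into smooth ones. We do not use the $p$-adic Riemann-Hilbert functor, except through \cite{BMP24} in Theorem D.

Section \ref{sec.prelim} records the results we quote. Section \ref{sec.small} relates big Cohen-Macaulay algebras to annihilators of small order, and Section \ref{sec.field} reduces to an algebraically closed residue field. Section \ref{sec.galois} contains the Galois cohomology. Theorems A, B and C are proved in Section \ref{sec.main}, and Theorem D in Section \ref{sec.app}.

\section{Preliminaries}\label{sec.prelim}

A hat denotes $p$-adic completion unless we say otherwise, and $T\langle s\rangle=\wh{T[s]}$. The letters $\eps$ and $\delta$ denote positive rational numbers. An element or a module is \emph{$g$-almost zero} if it is killed by $g^\delta$ for every $\delta$. Big Cohen-Macaulay algebras are balanced.

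\subsection{Test ideals and the absolute integral closure}
By definition \cite[Definitions 5.1, 6.2 and 6.9]{MS}, $\tau_B(\omega_R)$ is the annihilator in $\omega_R$ of the kernel of $H^d_\m(R)\to H^d_\m(B)$. If $K_R\ge0$ and $l(K_R+\Delta)=\Div f$, then $\tau_B(R,\Delta)$ is defined in the same way after multiplying this map by $f^{1/l}$. Note that $H^d_\m(\wh{R^+})=H^d_\m(R^+)$. By Cohen's structure theorem, $R^+=A^+$ for a subring $A$ of the following kind.

\begin{setting}\label{set.A}
Let $A=C\ps{x_1,\dots,x_n}$, where $C$ is a Cohen ring with residue field $k$ of characteristic $p$. Let $\m$ be its maximal ideal, and put
\[
d=n+1,\quad x=x_1\cdots x_n,\quad K=\Frac A,\quad \ov K=\Frac A^+,\quad M=H^d_\m(A^+).
\]
Let $A_e=A[p^{1/p^e},x_1^{1/p^e},\dots,x_n^{1/p^e}]\subseteq A^+$ and $A_\infty=\bigcup_eA_e$. Each $A_e$ is regular, and $A_\infty$ is free over $A$.
\end{setting}

\begin{theorem}[{\cite[Theorems 3.1 and 5.1, Corollary 5.17]{Bha}}]\label{thm.bhatt}
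The ring $\wh{A^+}$ is big Cohen-Macaulay over every finite subextension of $A^+$, and $A^+/p$ is flat over $A/p$. If $Y\to\Spec A$ is an alteration and $Y^+$ is its normalization in $\ov K$, then $R\Gamma(Y^+,\cO/p)=A^+/p$.
\end{theorem}

Thus the $p^\eps$-torsion submodule $M[p^\eps]$ equals $H^n_\m(A^+/p^\eps)$. It consists of the \v Cech classes $[w]$ with $w\in p^{-\eps}A^+[1/x]$, and for such $w$,
\begin{equation}\label{eq.zero}
[w]=0\iff w\in A^+[1/x]+\textstyle\sum_i p^{-\eps}A^+[x_i/x].
\end{equation}
We also use the following consequence of the Koszul resolution. If a regular system of parameters of a regular local ring $S$ is a regular sequence on an $S$-algebra $B$, then $B/IB$ is flat over $S/I$ for every ideal $I$ of finite colength.

\subsection{Almost purity}
Let $\mathcal A$ be a perfectoid ring and $g\in p\mathcal A$. Let $S$ be a finite, finitely presented $\mathcal A$-algebra with an action of a finite group $H$ that makes it a Galois cover over $\mathcal A[1/g]$. By \cite[Theorem 10.9]{BS} there is a universal perfectoid $S$-algebra $S_{\rm perfd}$. Put $\Lambda=\mathcal A/p$ and $\Sigma=S_{\rm perfd}/p$. A \emph{trace functional} is a $\Lambda$-linear map $\Sigma\to\Lambda$ whose composite with $\Lambda\to\Sigma$ has the form $u\mapsto\sum_{\sigma\in H}\sigma(bu)$ for some $b\in\Sigma$.

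\begin{lemma}\label{lem.purity}
There is an ideal $\mathfrak j\subseteq\Lambda$ with the following properties.
\begin{enumerate}
\item If $\mathcal B$ is a perfectoid $\mathcal A$-algebra containing compatible $p$-power roots of $g$, then $\mathfrak j$ generates the ideal $(g^{1/p^\infty})$ of $\mathcal B/p$.
\item For $c\in\mathfrak j$ we have $c\cdot{\rm id}_\Sigma=\sum a_i\phi_i$, with $a_i\in\Sigma$ and trace functionals $\phi_i$.
\item For $c\in\mathfrak j$ there is $e\in\Sigma\otimes_\Lambda\Sigma$ that maps to $c$ under multiplication and satisfies $(u\otimes1)e=(1\otimes u)e$ for all $u\in\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak j$ be the image of $(g)_{\rm perfd}$. It is idempotent and satisfies (a) by \cite[Section 10.1]{BS}. It kills the $p$-torsion of any perfectoid $\mathcal A$-algebra. So by \cite[Theorem 10.9]{BS} it kills the kernels and cokernels of $\Lambda\to\Sigma^H$ and $\Sigma\otimes_\Lambda\Sigma\to\prod_H\Sigma$.

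It suffices to treat $c=c_1c_2c_3$ with $c_i\in\mathfrak j$. Choose $e_0=\sum a_i\otimes b_i$ such that $\sum a_i\sigma(b_i)$ is $c_1$ for $\sigma=1$ and $0$ otherwise. For (c) take $e=c_2c_3e_0$. For (b), let $\phi_i(u)$ be $c_3$ times any preimage in $\Lambda$ of $c_2\sum_\sigma\sigma(b_iu)$.
\end{proof}

\subsection{A Jacobian criterion}

\begin{lemma}\label{lem.jac}
Let $\n$ be a maximal ideal of $A[y_1,\dots,y_N][1/p]$. The partial derivatives in the $x_i$ and $y_j$ give an isomorphism $\n/\n^2\to\kappa(\n)^{n+N}$. Consequently, for an extension of Cohen rings $C\subseteq C'$, the map $A[1/p]\to C'\ps{x_1,\dots,x_n}[1/p]$ is regular.
\end{lemma}
\begin{proof}
The ring $A[1/p]$ is Jacobson, and its residue fields at closed points are finite over $C[1/p]$. Hence so is $\kappa(\n)$. The minimal polynomials of the $x_i$ and $y_j$ are separable, so the map is surjective. Its source has dimension at most $n+N$, so it is bijective.

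Now let $\q\subset A[1/p]$ be a prime of height $h$. Apply the first assertion at a regular closed point of $V(\q)$. We find $h$ generators of $\q A_\q$ whose Jacobian matrix has rank $h$ modulo $\q$. They are part of a regular system of parameters at every prime over $\q$. So the flat map in question has regular fibers, and these have characteristic zero.
\end{proof}

\section{Small classes in local cohomology}\label{sec.small}

Our goal here is to replace big Cohen-Macaulay algebras by a Galois invariant condition on $M$. We work in Setting \ref{set.A}.

\begin{definition}
A class $\eta\in M$ is \emph{small} if $\inf\{v(c): c\in A^+,\ c\eta=0\}=0$ for every extension $v$ to $\ov K$ of the $\m$-adic order valuation of $A$.
\end{definition}

The small classes form a $\Gal(\ov K/K)$-stable $A^+$-submodule. It contains the $g$-almost zero classes for every $g\ne0$. \emph{A nonzero element of $H^n_\m(A_\infty/p)$ never has small image in $M$.} Indeed, it comes from some $A_e/(p,x_1^l,\dots,x_n^l)$, so by flatness its annihilator in $A^+$ lies in $\m_{A_e}A^+$.

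The next proof ends with the solid closure argument of \cite[Lemma 5.6]{MS}.

\begin{proposition}\label{prop.Bsmall}
Let $B$ be a big Cohen-Macaulay $A^+$-algebra. If $\eta\in M[p]$ maps to zero in $H^d_\m(B)$, then $\eta$ is small.
\end{proposition}
\begin{proof}
Write $\eta=[u/px^l]$ and $I=(p,x_1^l,\dots,x_n^l)$. Then $u\in IB$, and the annihilator of $\eta$ is $\mathfrak a=(IA^+:u)$. Choose a normal finite Galois extension $S\subseteq A^+$ of $A$ containing $u$, and $0\ne g\in pA$ with $S[1/g]$ \'etale over $A$.

The $\m$-adic completion $\mathcal B$ of $A^+$ is perfectoid \cite[Proposition 2.2.1]{And}. It is an algebra over $A'=W(\ov k)\ps{x_1,\dots,x_n}$ for a suitable embedding $C\subseteq W(\ov k)$; see \cite[proof of Theorem 4.5]{MS}. So it is an algebra over the perfectoid ring $\mathcal A=\wh{A'_\infty}$. Apply Lemma \ref{lem.purity} to $S\otimes_A\mathcal A$. We obtain maps $\Sigma\to\mathcal B/I=A^+/I\to B/I$.

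Let $\mathfrak a_0$ be the annihilator of $u$ in $\Sigma/I$. Since $B/I$ is flat over $\Lambda/I$, the annihilator of $u\otimes1$ in $\Sigma\otimes_\Lambda B/I$ is $\mathfrak a_0\otimes B/I$. It contains the image of each element $e$ from Lemma \ref{lem.purity}(c), because $1\otimes u=0$. Applying multiplication gives $\mathfrak j\cdot B/I\subseteq\mathfrak a_0\cdot B/I$. Hence $g^\delta\in\mathfrak aB$ for every $\delta$.

Now $B$ is solid over every finite subextension of $A^+$, and solid closure is contained in integral closure \cite[Corollary 2.4 and Theorem 5.10]{Hoc}. So $g^\delta$ is integral over $\mathfrak a$. Thus $\inf v(\mathfrak a)\le\delta v(g)$ for all $\delta$ and all $v$.
\end{proof}

\begin{setting}\label{set.g}
Assume that $k$ is algebraically closed, so $C=W:=W(k)$. Call $g\in A$ \emph{admissible} if it is a nonzero multiple of $px$. For such $g$, let $K_g\subseteq\ov K$ be the maximal extension of $K$ unramified over $A[1/g]$, and let $\ov A_g=A^+\cap K_g$.

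A \emph{layer} is a normal ring $S\subseteq\ov A_g$, finite and Galois over a specified $A_e$, such that $\Frac S\cap\Frac A_\infty=\Frac A_e$. The layers form a directed system with union $\ov A_g$, since each finite Galois extension of $\Frac A_\infty$ descends to some $\Frac A_e$. Let $\Sigma_S$ be the ring $\Sigma$ attached to the $\wh{A_\infty}$-algebra $S\otimes_{A_e}\wh{A_\infty}$. Here $\Lambda=A_\infty/p$.
\end{setting}

Arguments with traces like the following appear in \cite{CLM}.

\begin{lemma}\label{lem.trace}
In Setting \ref{set.g} the following hold.
\begin{enumerate}
\item If $\xi\in H^n_\m(\Sigma_S)$ has small image in $M$, then every trace functional kills $\xi$.
\item Let $E$ be an $A/p$-module. If every trace functional kills $\xi\in\Sigma_S\otimes_AE$, then the image of $\xi$ in $\ov A_g\otimes_AE$ is $g$-almost zero.
\item $H^j_\m(\ov A_g/p)$ is $g$-almost zero for $j<n$.
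\item An element of $H^n_\m(\ov A_g/p)$ with small image in $M$ is $g$-almost zero.
\end{enumerate}
\end{lemma}
\begin{proof}
First, the completion of $\ov A_g$ is perfectoid. Frobenius $\ov A_g/p^{1/p}\to\ov A_g/p$ is injective by normality. It is surjective because, for $u\in\ov A_g$, the equation $X^{p^2}-pX=u$ defines a cover that is \'etale after inverting $p$. By the universal property, this completion is the completed colimit of the rings $(S\otimes_{A_e}\wh{A_\infty})_{\rm perfd}$. So $\ov A_g/p=\varinjlim\Sigma_S$. The maps $\Sigma_S\to A^+/p$ are equivariant for $\Gal(\ov K/\Frac A_\infty)$, which surjects onto the Galois group of $S/A_e$.

In (a) it follows that, for a trace functional $\phi$, the element $\phi(\xi)\in H^n_\m(A_\infty/p)$ has small image in $M$. So it is zero. Part (b) follows from Lemma \ref{lem.purity}(a) and (b). So does (c), because multiplication by $c\in\mathfrak j$ on $\Sigma_S$ factors through a free $A/p$-module. Part (d) follows from (a) and (b) with $E=H^n_\m(A/p)$.
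\end{proof}

\section{Enlarging the residue field}\label{sec.field}

We prove the following reduction. The work lies in the inseparable case, where Artin approximation does not apply directly.

\begin{proposition}\label{prop.descent}
Let $(A,\m,k)$ be an excellent henselian regular local ring of mixed characteristic and dimension $n+1$, with $p\notin\m^2$. There is a local embedding $A\subseteq A'=W(\ov k)\ps{x_1,\dots,x_n}$ such that $\m A'$ is maximal and $IA'^+\cap A^+=IA^+$ for every ideal $I\subseteq A$.
\end{proposition}

We use Popescu's theorem that a regular map of Noetherian rings is a filtered colimit of smooth maps. We also use its consequence, Artin approximation for excellent henselian local rings \cite{Pop}.

\begin{lemma}\label{lem.omega}
Let $S=k\ps{x_1,\dots,x_n}$ and $\Omega=\Omega_{S/\mathbb F_p}$. Every finite subset of $\Omega$ lies in the span of finitely many elements that are linearly independent in $\Omega\otimes_Sk$.
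\end{lemma}
\begin{proof}
Let $\partial$ range over the derivations of $S$.

\begin{claim}
The map $\Omega\to\prod_\partial S$ is injective after tensoring with any finite $S$-module.
\end{claim}
\begin{proof}[Proof of Claim]
Both modules are flat, so it suffices to treat $S/\q$ for a prime $\q$. Suppose $df_1,\dots,df_s$ are independent in $\Omega\otimes\kappa(\q)$, and $\sum a_i\partial f_i\in\q$ for all $\partial$. We must show that all $a_i\in\q$.

Let $S'=S\ps{u,y_1,\dots,y_s}$, and let $\q'$ be the kernel of the map $S'\to\kappa(\q)^{1/p}\ps u$ with $y_i\mapsto uf_i^{1/p}$. It contains $F_i=u^pf_i-y_i^p$. Since $S\to S'$ is regular, the forms $dF_i=u^pdf_i$ are independent in $\Omega_{S'/\mathbb F_p}\otimes\kappa(\q')$. So the $F_i$ are part of a regular system of parameters of $S'_{\q'}$.

Nagata's Jacobian criterion \cite[Theorem 30.10]{Mat} says that the Jacobian matrix of a prime in a power series ring over a field, taken with respect to all derivations, has rank equal to the height. It provides derivations $D_l$ of $S'$ with $\det(D_lf_i)\notin\q'$. The coefficients of $D_l|_S$ as a series in $u,y$ are derivations of $S$. Hence $\sum a_iD_lf_i\in\q'$ for all $l$, and so $a_i\in\q'\cap S=\q$.
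\end{proof}

Given $\omega\in\Omega^r$, let $Q\subseteq S^r$ be the submodule of all vectors $\partial\omega$. Choose minimal generators $q_l=\partial_l\omega$. By the claim, $\omega$ vanishes in $(S^r/Q)\otimes\Omega$, so $\omega=\sum q_l\otimes\omega_l$. Applying the $\partial_{l'}$ shows that $(\partial_{l'}\omega_l)$ is the identity matrix modulo the maximal ideal. So the $\omega_l$ are as required.
\end{proof}

Now let $A$ be as in Setting \ref{set.A}, and fix $N\ge1$ and a power $q$ of $p$. Write $A/p^N=\varinjlim S_i$, with $S_i$ local and essentially smooth over $\bZ/p^N$, and with local transition maps. A \emph{Frobenius lift} $S_i\to S_j/p^l$ is a ring map that agrees modulo $p$ with the transition map followed by the $q$-th power map.

\begin{lemma}\label{lem.lift}
For each $i$ and $1\le l\le N$ there is $i'\ge i$ with the following property. For $j\ge i'$, every Frobenius lift $S_{i'}\to S_j/p^l$ agrees on $S_i$ with a Frobenius lift $S_j\to S_j/p^l$.
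\end{lemma}
\begin{proof}
By Lemma \ref{lem.omega}, for some $i_1\ge i$ the image of $\Omega_{S_i/p}$ in $\Omega_{S_{i_1}/p}$ lies in the span of elements that are independent in $\Omega_{A/p}\otimes k$. For $j\ge i_1$ these elements are part of a basis of the free module $\Omega_{S_j/p}$. So every derivation from $S_{i_1}$ to an $S_j/p$-module agrees on $S_i$ with a derivation of $S_j$.

We induct on $l$, the case $l=1$ being trivial. Let $i'$ be the index given for $(i_1,l-1)$, and let $\psi':S_{i'}\to S_j/p^l$ be a Frobenius lift. By induction and formal smoothness there is a Frobenius lift $\psi:S_j\to S_j/p^l$ that agrees with $\psi'$ on $S_{i_1}$ modulo $p^{l-1}$. On $S_{i_1}$, the difference $\psi'-\psi$ is a derivation into $p^{l-1}S_j/p^lS_j$, regarded as a module through the $q$-th power map. It agrees on $S_i$ with a derivation of $S_j$. Add that derivation to $\psi$.
\end{proof}

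\begin{proof}[Proof of Proposition \ref{prop.descent}]
Consider the following property of an extension of domains $A\subseteq A'$:
\begin{equation}\label{eq.Q}
\text{every finite type $A$-algebra that maps to $A'$ also maps to $A^+$.}
\end{equation}
It implies $IA'^+\cap A^+=IA^+$. Indeed, suppose $z=\sum u_if_i\in A^+$ with $f_i\in I$, where the $u_i$ are integral over a finitely generated subalgebra $D\subseteq A'$. A map $D\to A^+$ extends to $D[u_i]$ and sends $z$ to a Galois conjugate. This conjugate lies in $IA^+$, which is Galois stable.

The strict henselization of $A$ is excellent and integral over $A$. The map to its completion satisfies \eqref{eq.Q} by Artin approximation. So we may assume that $A=C\ps{x_1,\dots,x_n}$ with $k$ separably closed. Choose a lift $\varphi$ of Frobenius to $C$, and extend it to $A$ by $x_i\mapsto x_i^p$. Let $C=C_0\subseteq C_1\subseteq\cdots$ be the direct system with transition maps $\varphi$. The completion of its union is $W(\ov k)$. This defines $A\subseteq A'$. We verify \eqref{eq.Q} for a given $D\to A'$.

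\emph{Step 1: reduction modulo $p^N$.} By Lemma \ref{lem.jac} and Popescu's theorem, $D\to A'[1/p]$ factors through a smooth $A[1/p]$-algebra. Replace $D$ by the subalgebra of the latter generated by the image of $D$ and by large $p$-power multiples of a set of generators. Then $D$ still maps to $A'$, and $D[1/p]$ is smooth. By Elkik's approximation lemma \cite[Lemme 1]{Elk}, there is $N$ such that a $p$-complete, $p$-torsion free $A$-algebra $E$ receives a map from $D$ as soon as $E/p^N$ does. A nonzero finite free $A$-algebra maps to $A^+$. So it suffices to find such an algebra $E$ with a map $D\to E/p^N$.

\emph{Step 2: a semilinear solution.} The ring $\bigcup_eC_e\ps{x_1,\dots,x_n}/p^N$ is Noetherian, since the transition maps are flat and extend maximal ideals to maximal ideals. It is henselian, with completion $A'/p^N$. It is excellent by Kunz's theorem, since its reduction modulo $p$ is $F$-finite. By Artin approximation, $D$ maps to $C_e\ps{x_1,\dots,x_n}/p^N$ for some $e$. Applying $\varphi^e$ gives a ring map $\alpha:D\to A/p^N$ that restricts to $\varphi^e$ on $A$.

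\emph{Step 3: a finite free algebra.} Put $q=p^e$. Write $D/p^N=D_i\otimes_{S_i}A/p^N$ with $D_i$ finitely presented over some $S_i$, and take $i'$ from Lemma \ref{lem.lift} with $l=N$. For large $j$, the map $\varphi^e:S_{i'}\to A/p^N$ factors through a Frobenius lift $\psi':S_{i'}\to S_j$, and $\alpha|_{D_i}$ factors through a map $D_i\to S_j$ that restricts to $\psi'$ on $S_i$. Choose a Frobenius lift $\psi:S_j\to S_j$ that agrees with $\psi'$ on $S_i$. Then $D$ maps as an $A$-algebra to
\[
E_N=(A/p^N)\otimes_{S_j,\psi}S_j .
\]
Let $t_1,\dots,t_r\in S_j$ lift a $p$-basis of $S_j/p$, and put $y_a=1\otimes t_a$. The map $\psi$ is finite flat, as one checks modulo $p$. So $E_N$ is free on the monomials in $y$ with all exponents less than $q$, and it has relations $y_a^q=t_a+pf_a(y)$. Lift their coefficients to $A$, and take $E=A\langle y\rangle/(y_a^q-t_a-pf_a)_a$. These equations form a regular sequence modulo $p$. So $E$ is free on the same monomials, and $E/p^N=E_N$.
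\end{proof}

\section{Galois cohomology on alterations}\label{sec.galois}

In this section we work in Setting \ref{set.g}. We show that Galois cohomology agrees with coherent cohomology after passing to a larger alteration, up to a small power of $p$.

\begin{definition}
A \emph{model} is a pair $(Y,g)$, where $g$ is admissible and $Y\to\Spec A$ is a normal alteration whose function field $L$ is a subfield of $K_g$. A model $(Y',g')$ \emph{dominates} it if $g\mid g'$, $L\subseteq L'$, and the induced map $Y'\dashrightarrow Y$ is a morphism. A model is \emph{resolved} if $Y[1/p]$ is regular and $\Div g$ has simple normal crossings support on it.
\end{definition}

Every model is dominated by a resolved one. Indeed, resolve the excellent $\bQ$-scheme $Y[1/p]$ by a blowup \cite{Tem}, extend the blowup to $Y$, and normalize.

Put $G=\Gal(K_g/L)$. For an affine open $\Spec T\subseteq Y$, let $\ov T$ be the integral closure of $T$ in $K_g$. Then $\ov T[1/g]$ is a pro-(finite \'etale) $G$-torsor over $T[1/g]$. The continuous cochain complexes
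\[
\cG_\delta(T)=C^\bullet\big(G,(g^{-\delta}\ov T)/p\big)
\]
form a complex $\cG_\delta$ of quasi-coherent sheaves on $Y$. Let $\cK_\delta$ be the cone of $\cO_Y/p\to\cG_\delta$. These complexes are functorial for domination and for increasing $\delta$. Objects attached to $(Y',g')$ carry a prime, and $H^j_\m(Y,-)$ denotes cohomology with supports in the closed fiber.

\begin{theorem}\label{thm.key}
Let $(Y,g)$ be a model and let $\eps>0$. There are a dominating model $(Y',g')$ with $p^\eps\in L'$, and $\delta_0>0$, such that $p^\eps$ kills the image of
\[
H^j_\m(Y,\cK_\delta)\to H^j_\m(Y',\cK'_\delta)
\]
for all $j\le n$ and all $\delta\le\delta_0$.
\end{theorem}

\subsection{Charts}
Fix a resolved model $(Y,g)$ and a valuation ring $V$ of $\ov K$ that contains $A$ and in which $p$ is not a unit. Fix an affine open $\Spec T\subseteq Y$ with $T\subseteq V$. The ring $T[1/p]$ is regular, but it need not be smooth over $A[1/p]$. The next lemma gets around this.

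\begin{lemma}\label{lem.chart}
There are nonzero elements $a,z_1,\dots,z_r\in T$, a finite set $F\subseteq V$, an affinoid adic space $U$ with $D=\cO^+(U)$, and $W$-algebra maps $T\to D$ and $P:=A[Z_1,\dots,Z_r]\to D$ with $Z_i\mapsto z_i$, such that the following hold.
\begin{enumerate}
\item $D[1/p]$ is a flat $T[1/pa]$-algebra. On $\Spec T[1/pa]$ the element $z=z_1\cdots z_r$ defines a simple normal crossings divisor, and $g$ is a unit times a monomial in the $z_i$.
\item $U\to\Spa(\wh P[1/p],\wh P)$ is a composite of rational embeddings and finite \'etale maps.
\item For every normal finite type $T[F]$-algebra $T'\subseteq\ov K$ there is a $T$-algebra map $D\to\wh{T'}$ such that $A\subseteq P\to D\to\wh{T'}$ is the structure map.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $V$ defines a point of $\Spa(\wh T[1/p],\wh T)$. Through the section $s=0$ we regard it as a point $v$ of
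\[
X=\Spa(T\langle s\rangle[1/p],T\langle s\rangle),\qquad s=(s_1,\dots,s_n).
\]
Let $\n$ be a maximal ideal of $T[1/p]$ containing the support of $v$. Choose a regular system of parameters $z_1,\dots,z_r\in T$ at $\n$ in which $g$ is a unit times a monomial. Write $T=A[y_1,\dots,y_N]/J$, and lift $z_i$ to $\wt z_i\in A[y]$. By Lemma \ref{lem.jac}, $J$ has generators $f_1,\dots,f_{n+N-r}$ at $\n$ such that the square matrix $\partial(f,\wt z)/\partial(x,y)$ is invertible there. Choose $a\notin\n$ so that all this holds on $T[1/pa]$.

Taylor's formula converges $p$-adically and defines an automorphism $\sigma$ of $A\langle s\rangle$ with $\sigma(x_i)=x_i+ps_i$ and $\sigma(s_i)=s_i$. Map $P$ to $T\langle s\rangle$ by $\sigma$ on $A$ and by $Z_i\mapsto z_i$. Applying $\sigma^{-1}$ identifies this $P$-algebra with the quotient of $\wh P\langle s,y\rangle$ by the elements
\[
f(x-ps,y)\quad(f\in J),\qquad \wt z_i(x-ps,y)-Z_i .
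\]
Where $a\ne0$ we need only the chosen $f_j$. The Jacobian determinant with respect to $(s,y)$ is then $(-p)^n\det\partial(f,\wt z)/\partial(x,y)$. So $X\to\Spa(\wh P[1/p],\wh P)$ is \'etale near $v$. An \'etale map is locally an open embedding followed by a finite \'etale map \cite[Lemma 2.2.8]{Hub}. Hence $v$ has a rational neighborhood $U\subseteq\{a\ne0\}$ satisfying (b). Rational localizations of $X$ are flat, so (a) holds.

Finally, $U\cap\{s=0\}$ contains a rational neighborhood $\{|h_i|\le|h_0|\ne0\}$ of $v$ with all $h_i\in T$. Take $F=\{h_i/h_0\}$. For $T'$ as in (c), the ring $\wh{T'}$ is normal by excellence, and $s=0$ maps $\Spa(\wh{T'}[1/p],\wh{T'})$ into $U$. This proves (c).
\end{proof}

\subsection{The Kummer tower of a chart}
Let $w=(x_1,\dots,x_n,Z_1,\dots,Z_r)$ and $Z=Z_1\cdots Z_r$. For positive integers $m$, ordered by divisibility, put $P_m=P[\mu_m,w_1^{1/m},\dots,w_{n+r}^{1/m}]$ and $P_\infty=\bigcup P_m$. Then $P_\infty$ is free over $P_m$, and $\wh{P_\infty}$ is perfectoid. The Galois group of $P_\infty/P$ is $\Theta=\wh\bZ(1)^{n+r}\rtimes\bZ_p^\times$, with $\wh\bZ$ the profinite completion of $\bZ$. If $p^u$ exactly divides $m$ and $u\ge2$, the subgroup fixing $P_m$ is
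\[
\Theta_m=m\wh\bZ(1)^{n+r}\rtimes(1+p^u\bZ_p).
\]
For $m\le\infty$, let $D_m$ be the integral closure of $D$ in $D[1/p]\otimes_PP_m$. By Lemma \ref{lem.chart}(b) and \cite[Theorems 6.3 and 7.9]{Sch12}, the base change $U_\infty$ of $U$ to $\wh{P_\infty}$ is affinoid perfectoid. By the construction of fiber products, $\cO^+(U_\infty)$ is the closure of $D_\infty$ in $(D\otimes_PP_\infty)^\wedge[1/p]$. As it is bounded, it equals $\wh{D_\infty}$, and a power of $p$ multiplies $D_\infty$ into $D\otimes_PP_\infty$.

Fix $b\ge2$ and put $\pi=\zeta_{p^b}-1$. The following is a variant of \cite[Lemma 4.5]{Sch13}.

\begin{lemma}\label{lem.approx}
For all sufficiently divisible $m$ we have $\pi D_\infty\subseteq D_m\otimes_{P_m}P_\infty\subseteq D_\infty$.
\end{lemma}
\begin{proof}
Call a map $B\to B'$ of $W[\mu_{p^\infty}]$-algebras \emph{nearly of finite type} if, for each $\rho$ in the maximal ideal of $W[\mu_{p^\infty}]$, there is a finite set $F'\subseteq B'$ with $\rho B'\subseteq B[F']+p^2B'$. This property is stable under composition. By almost purity \cite[Theorem 7.9]{Sch12}, it holds for the rings $\cO^+$ of a finite \'etale map of affinoid perfectoids.

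It also holds for a rational embedding. By \cite[Theorem 6.3 and Lemma 6.4]{Sch12}, in that case $B'$ is almost the completion of $B[(f_1/f_0)^{1/p^\infty},\dots,(f_t/f_0)^{1/p^\infty}]$. Here the $f_i$ have compatible roots in $B$, and $f_0$ divides a power of $p$ in $B'$. Multiplication by $f_0^{t/p^e}$ carries every monomial into $B[(f_i/f_0)^{1/p^e}]$. Now take $e$ so large that $f_0^{t/p^e}$ divides a given $\rho$ in $B'$, and adjoin the quotient to the finite set.

So $\wh{P_\infty}\to\wh{D_\infty}$ is nearly of finite type. For $\rho=\pi$ we may take $F'\subseteq D_m$ for some $m$. With $D'=D_m\otimes_{P_m}P_\infty$ we get $\pi D_\infty\subseteq D'+p\pi D_\infty$. Iterating gives $\pi D_\infty\subseteq D'+p^j\pi D_\infty$ for all $j$. The right side is $D'$ for large $j$.
\end{proof}

\begin{lemma}\label{lem.tate}
Suppose $p^b\mid m$. Put $m'=p^bm$, and let $0<\gamma<1/m'$ be rational. Let $N$ be a $P_m/p$-module with trivial $\Theta_m$-action. Then $N\otimes_{P_m}P_{m'}$ is an equivariant direct summand of $N\otimes_{P_m}Z^{-\gamma}P_\infty$, and the $\Theta_m$-cohomology of its complement is killed by $\pi^2$.
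\end{lemma}
\begin{proof}
Let $p^u$ exactly divide $m$. Put $\Theta^\circ=m\wh\bZ(1)^{n+r}$ and $O=W[\mu_m]$. We have $W[\mu_{p^\infty}]=O\oplus\bigoplus_{l>u}X_l$, where $X_l$ is the $O$-span of the primitive $p^l$-th roots of unity and has a basis consisting of such roots. Also
\[
N\otimes_{P_m}Z^{-\gamma}P_\infty=\bigoplus_\alpha Nw^\alpha\otimes_OW[\mu_{p^\infty}].
\]
Here $\alpha$ has rational entries, in $[0,\frac1m)$ for the $x_i$ and in $[-\gamma,\frac1m-\gamma)$ for the $Z_i$. Since $\gamma<1/m'$, the module $N\otimes P_{m'}$ is the sum of the terms with $m'\alpha$ integral, omitting the $X_l$ with $l>u+b$. We treat the other summands by the Hochschild--Serre spectral sequence. It has two columns, because $1+p^u\bZ_p\cong\bZ_p$.

Suppose $m'\alpha$ is not integral. Then some element of $\Theta^\circ$ acts on $w^\alpha$ by a root of unity $\zeta$ with $\zeta^{p^b}\ne1$. The $\Theta^\circ$-cohomology is killed by $\zeta-1$, which divides $\pi$. So the $\Theta_m$-cohomology is killed by $\pi^2$.

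Suppose $m'\alpha$ is integral and $l>u+b$. The standard generators of $\Theta^\circ$ act on $w^\alpha$ by elements $\zeta_i\in\mu_{p^b}\subseteq O$. So the $\Theta^\circ$-cohomology is $H^*(\Theta^\circ,Nw^\alpha)\otimes_OX_l$. An element of $1+p^u\bZ_p$ acts on the Koszul complex computing the first factor through products of sums $1+\zeta_i+\dots+\zeta_i^{\chi-1}$ with $\chi\equiv1\bmod p^u$. These are $1$ modulo $p$, so that action is trivial. On the other hand, $\theta=1+p^{l-b}$ multiplies each basis element of $X_l$ by a primitive $p^b$-th root of unity. Thus $\theta-1$ acts as $\pi$ times an equivariant automorphism. Since $\theta-1$ kills the cohomology of $1+p^u\bZ_p$, so does $\pi$. Again $\pi^2$ kills the $\Theta_m$-cohomology.
\end{proof}

\subsection{From charts to alterations}

\begin{proposition}\label{prop.local}
With $(Y,g)$, $V$ and $T$ as above, let $\eps>0$. There are a finite set $F'\subseteq V$ containing $p^\eps$, an admissible $g_0$, and $\delta_0>0$ with the following property. Suppose that $(Y',g')$ dominates $(Y,g)$, that $g_0\mid g'$, and that $\Spec T'\subseteq Y'$ is an affine open with $T[F']\subseteq T'$. Then $p^\eps$ kills the image of $H^j(\cK_\delta(T))\to H^j(\cK'_\delta(T'))$ for $j\le n$ and $\delta\le\delta_0$.
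\end{proposition}
\begin{proof}
\emph{Step 1: choices.} Take a chart from Lemma \ref{lem.chart}, and choose $b$ with $\pi^{n+8}\mid p^\eps$. Choose $m$ divisible by $p^b$ as in Lemma \ref{lem.approx}. Put $m'=p^bm$ and $E=D_m\otimes_{P_m}P_{m'}$. The groups $H^j(\Theta_{m'},\mathbb F_p)$ are finite. So for some multiple $m''$ of $m'$ they restrict to zero on $\Theta_{m''}$ for $0<j\le n$. Since $\Theta_{m'}$ acts trivially on $E$,
\begin{equation}\label{eq.res}
H^j(\Theta_m,E/p)\to H^j(\Theta_{m''},E/p)\quad\text{is zero for }0<j\le n.
\end{equation}
Choose an integer $c>0$ such that $g$ divides $h=(pz)^c$ both in $T[1/pa]$ and in $D$. Choose $\delta_0$ with $c\delta_0<1/m'$ and $p^{c\delta_0}\mid\pi$. Let $F'$ consist of $F$, $p^\eps$, $\mu_{m''}$, and the $m''$-th roots of the $x_i$ and $z_i$. Choose $g_0$ so that $h\mid g_0$ in $T$ and all roots of the $z_i$ lie in $K_{g_0}$.

\emph{Step 2: an intermediate complex.} Put
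\[
T_\infty=T[1/pa]\otimes_{W[Z_1,\dots,Z_r]}W[\mu_l,Z_1^{1/l},\dots,Z_r^{1/l}:l\ge1].
\]
By Abhyankar's lemma \cite[XIII, 5.2]{SGA}, the normalization $\wt T$ of $T_\infty$ in $T_\infty[1/z]\otimes_T\ov T$ is a pro-(finite \'etale) $G$-torsor over $T_\infty$. Let $\wt D$ be the integral closure of $D$ in $D_\infty[1/p]\otimes_{T_\infty}\wt T$. It is a discrete $\Theta\times G$-module, and $z$ is a nonzerodivisor on it. The element $h^\delta/g^\delta$ lies in $\wt T$ and is integral over $D$. So $g^{-\delta}\ov T$ maps to $h^{-\delta}\wt D$. Put
\[
\mathcal H=C^\bullet\big(\Theta_m\times G,(h^{-\delta}\wt D)/p\big).
\]

\begin{claim}
For $\delta\le\delta_0$, the cohomology of the cone of $C^\bullet(\Theta_m,E/p)\to\mathcal H$ is killed by $\pi^{n+8}$ in degrees at most $n$.
\end{claim}
\begin{proof}[Proof of Claim]
The map is obtained by applying $R\Gamma(\Theta_m,-)$ to the composite
\begin{multline*}
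E/p\to(D_m\otimes_{P_m}Z^{-c\delta}P_\infty)/p\to(z^{-c\delta}D_\infty)/p\\
\to R\Gamma\big(G,(z^{-c\delta}\wt D)/p\big)\to R\Gamma\big(G,(h^{-\delta}\wt D)/p\big).
\end{multline*}
We bound the four cones. The first contributes a factor $\pi^2$ by Lemma \ref{lem.tate}. The second and fourth maps come from inclusions of $p$-torsion free modules with cokernel killed by $\pi$, by Lemma \ref{lem.approx} and the choice of $\delta_0$. Each contributes $\pi^2$.

For the third, consider a finite quotient of $G$. As for $D_\infty$, the completion of the corresponding subring of $\wt D$ is the ring $\cO^+$ of a finite \'etale Galois cover of $U_\infty$. By almost purity it is a $p$-almost Galois extension of $\wh{D_\infty}$. In the colimit, the cone of $D_\infty/p\to R\Gamma(G,\wt D/p)$ has cohomology in degrees $\ge-1$, all killed by $\pi$. This persists after twisting by the $G$-invariant element $z^{-c\delta}$. So the third cone contributes $\pi^{n+2}$ in degrees at most $n$.
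\end{proof}

\emph{Step 3: factorization.} Lemma \ref{lem.chart}(c) gives $D\to\wh{T'}$. Extend $P\to T'$ to a map $P_\infty\to\ov{T'}$. The action of $G'$ on the chosen roots and on $K_g$ defines a homomorphism $G'\to\Theta_{m''}\times G$. By normality $\wt T$ maps to $\ov{T'}[1/pa]$. The ring $\wh{T'}\otimes_{T'}\ov{T'}$ is a union of completions of normal excellent rings, so it is integrally closed in its localization at $p$. We therefore obtain an equivariant map
\[
\wt D\to\wh{T'}\otimes_{T'}\ov{T'}.
\]
It sends $E$ into the ring of $G'$-invariants, which is $\wh{T'}$ by flatness. Since $h\mid g'$, we get a commutative diagram
\[
\begin{CD}
T/p@>>>E/p@>>>T'/p\\
@VVV@VVV@VVV\\
\cG_\delta(T)@>>>\mathcal H@>>>\cG'_\delta(T').
\end{CD}
\]
The middle vertical map factors through $C^\bullet(\Theta_m,E/p)$. The map from that complex to $\cG'_\delta(T')$ factors through $C^\bullet(\Theta_{m''},E/p)$.

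Now apply the claim. An element of $\ker(T/p\to H^0\cG_\delta(T))$ has image in $E/p$ killed by $\pi^{n+8}$. This settles $j=-1$. For $0\le j\le n$, the image in $H^j(\mathcal H)$ of a class in $H^j\cG_\delta(T)$ comes from $H^j(\Theta_m,E/p)$ after multiplication by $\pi^{n+8}$. If $j=0$, this multiple comes from $T'/p$ in $H^0\cG'_\delta(T')$. If $j>0$, it vanishes in $H^j\cG'_\delta(T')$ by \eqref{eq.res}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.key}]
We may assume that $(Y,g)$ is resolved. Put $\eps'=\eps/(n+2)$. The valuation rings $V$ considered above form a closed subset of the Zariski--Riemann space of $\ov K$ over $A$, which is quasi-compact. So finitely many of the rings $T[F']$ given by Proposition \ref{prop.local} for $\eps'$ have the property that every $V$ contains one of them.

Choose a resolved dominating model $(Y',g')$ such that $g'$ is divisible by the corresponding elements $g_0$, and such that chosen generators of these finitely many $A$-algebras all define morphisms $Y'\to\mathbb P^1$. Let $y\in Y'$ have residue characteristic $p$. Some $V$ dominates $\cO_{Y',y}$, and a chosen generator that lies in $V$ then lies in $\cO_{Y',y}$. So Proposition \ref{prop.local} applies to an affine neighborhood of $y$. Hence $p^{\eps'}$ times the map $\cK_\delta\to\cK'_\delta$ vanishes on cohomology sheaves in degrees at most $n$, for all small $\delta$.

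For $j\le n$, the hypercohomology spectral sequence gives $H^j_\m(Y,\cK_\delta)$ a functorial filtration with at most $n+2$ steps. The map just constructed vanishes on its graded pieces. Perform the construction $n+2$ times in succession. The composite is zero, which proves the theorem.
\end{proof}

\section{Independence of the big Cohen-Macaulay algebra}\label{sec.main}

We now prove that small classes vanish. Until Theorem \ref{thm.small} we remain in Setting \ref{set.g}. We use three submodules of $M[p]$:
\begin{itemize}
\item $\cN$, the submodule of $p$-almost zero classes;
\item $H_S$, the image of $H^n_\m(S/p)$ for a finite extension $S\subseteq A^+$ of $A$, which is Artinian;
\item $M_g$, the set of $\xi\in M[p]$ such that $g^\delta\xi$ comes from $H^n_\m(\ov A_g/p)$ for every $\delta$.
\end{itemize}

\subsection{Finiteness}

\begin{proposition}\label{prop.finite}
\leavevmode
\begin{enumerate}
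\item Every small class in $M[p]$ lies in $\cN$.
\item Let $S\subseteq\ov A_g$ be normal and finite over $A$, and let $\eps>0$. There is a finite extension $S'$ such that $p^\eps\xi\in H_{S'}$ for every $\xi\in M_g$ fixed by $\Gal(\ov K/\Frac S)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider a model $(\Spec S,g)$, and put $J_\delta=H^n_\m((g^{-\delta}\ov A_g)/p)$. For $\delta<\delta'$, the transition maps on local cohomology are identified with multiplication by $g^{\delta'-\delta}$. So they vanish in degrees less than $n$, by Lemma \ref{lem.trace}(c). Subdividing $[\delta,\delta']$ shows that they vanish on the cohomology of $R\Gamma(G,\tau^{<n}R\Gamma_\m((g^{-\delta}\ov A_g)/p))$. We conclude:
\begin{equation}\label{eq.edge}
\text{the kernel and cokernel of $H^n_\m(\cG_\delta)\to J_\delta^G$ map to zero at every level $\delta'>\delta$.}
\end{equation}
For a dominating model $(Y',g')$, Theorem \ref{thm.bhatt} gives compatible maps
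\[
H^n_\m(Y',\cO/p)\to M[p],\qquad H^n_\m(Y',\cG'_\delta)\to H^n_\m((g'^{-\delta}A^+)/p).
\]
The image of the first lies in some $H_{S'}$. Indeed $R\Gamma(Y',\cO/p)$ is a perfect complex over $A/p$, so its map to $A^+/p$ factors through some $S'/p$.

(a) Lift the class to $\eta\in H^n_\m(S/p)$ for suitable $S$ and $g$. By Lemma \ref{lem.trace}(d), $\eta$ vanishes in every $J_\delta$. By \eqref{eq.edge} it vanishes in every $H^n_\m(\cG_\delta)$, so it comes from $H^{n-1}_\m(\cK_\delta)$. Given $\eps$, Theorem \ref{thm.key} shows that $p^\eps\eta$ vanishes in some $H^n_\m(Y',\cO/p)$, and hence in $M$.

(b) Take $(Y',g')$ and $\delta_0$ from Theorem \ref{thm.key} for $\eps/2$. Take $S'$ as above, containing $p^{\eps/2}$. Let $\xi$ be as in the statement. For every $\delta$, its image in $H^n_\m((g^{-\delta}A^+)/p)$ lifts to $J_\delta$. By Lemma \ref{lem.trace}(d), the lift becomes $G$-invariant at any higher level. By \eqref{eq.edge}, the image of $\xi$ therefore lifts to $H^n_\m(\cG_\delta)$ for every $\delta$. For $\delta\le\delta_0$, Theorem \ref{thm.key} now gives $\zeta_\delta\in H_{S'}$ with
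\[
g'^\delta(p^{\eps/2}\xi-\zeta_\delta)=0.
\]
Since $H_{S'}$ is Artinian, its intersection with $M[g'^\delta]$ is constant for $\delta\le\delta_1$, for some $\delta_1\le\delta_0$. So for these $\delta$, the element $g'^\delta$ kills $\zeta_\delta-\zeta_{\delta_1}$. Thus $p^{\eps/2}\xi-\zeta_{\delta_1}$ is $g'$-almost zero. By (a) it is killed by $p^{\eps/2}$, and so $p^\eps\xi\in H_{S'}$.
\end{proof}

\begin{lemma}\label{lem.length}
Assume that small classes vanish for all rings of smaller dimension as in Setting \ref{set.A}. Then $H_S\cap\cN$ has finite length for every finite extension $S$.
\end{lemma}
\begin{proof}
For a prime $\q\ni p$ of $A$, let $E(\q)$ be the top local cohomology of $A_\q/p$. It is the injective hull of $\kappa(\q)$ over $A/p$.

\begin{claim}
If $\q\ne\m$ and $0\neq g\in A$, then $A^+\otimes_AE(\q)$ has no nonzero $g$-almost zero element.
\end{claim}
\begin{proof}[Proof of Claim]
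We may check this after localizing at a prime of $A^+$ over $\q$. That localization is an absolute integral closure of the henselization of $A_\q$. By Proposition \ref{prop.descent} and Theorem \ref{thm.bhatt}, the localized module embeds in the module $M$ of a ring $A'$ of smaller dimension. There $g$-almost zero classes are small, hence zero.
\end{proof}

Enlarging $S$, we may assume that it is a layer for some admissible $g$. In the finite module $Q=\Hom_A(S,A/p)$, let $Q^+$ consist of the maps that extend to $A^+$. Let $Q^*$ be generated by the composites
\[
S\to\Sigma_S\xrightarrow{\phi}A_\infty/p\xrightarrow{\lambda}A/p,
\]
where $\phi$ is a trace functional and $\lambda$ is $A$-linear.

Let $\q\ne\m$, and suppose $Q^*$ kills $\xi\in S\otimes E(\q)$. Since $A_\infty$ is free over $A$, all trace functionals kill $\xi$. By Lemma \ref{lem.trace}(b) and the claim, $\xi$ vanishes in $A^+\otimes E(\q)$. So $Q^+$ kills $\xi$. The Matlis dual of $S\otimes E(\q)$ is the $\q$-adic completion of $Q_\q$, so this says that $Q^+_\q\subseteq Q^*_\q$. Hence $\m^lQ^+\subseteq Q^*$ for some $l$.

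Now let $\xi\in S\otimes E(\m)=H^n_\m(S/p)$ map into $\cN$. By Lemma \ref{lem.trace}(a), $Q^*$ kills $\xi$. So $Q^+$ kills $\m^l\xi$. The Matlis dual of $M[p]$ is $\Hom_A(A^+,A/p)$, so $\m^l\xi$ vanishes in $M$. Thus the Artinian module $H_S\cap\cN$ is killed by $\m^l$.
\end{proof}

\subsection{Frobenius}
The Frobenius map $A^+/p^{1/p}\to A^+/p$ induces
\[
F:M[p^{1/p}]\to M[p],\qquad F[w]=[w^p]\quad\text{for }w\in p^{-1/p}A^+[1/x].
\]
This map is additive and Galois equivariant, and $F(a\eta)=a^pF\eta$. In particular $F(\cN)\subseteq\cN$. The equational lemma of \cite{HH,HL} extends to $\cN$ as follows.

\begin{lemma}\label{lem.eq}
If $\eta\in\cN$ and $F^e\eta=\sum_{j<e}a_jF^j\eta$ with $a_j\in A$, then $\eta=0$.
\end{lemma}
\begin{proof}
Put $\rho=p^{1/p^e}$ and $f(X)=X^{p^e}-\sum_{j<e}a_jX^{p^j}$. Write $\eta=[w]$ with $w\in\rho^{-1}A^+[1/x]$. Then $F^j\eta=[w^{p^j}]$ for $j\le e$, so $[f(w)]=0$. By \eqref{eq.zero},
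\[
f(w)=b_0+b_1+\dots+b_n,\qquad b_0\in A^+[1/x],\quad b_i\in p^{-1}A^+[x_i/x]\quad(i\ge1).
\]
For $i\ge1$ choose $c_i\in\ov K$ with $f(c_i)=b_i$. Multiplying this equation by $p$ shows that $\rho c_i$ is integral over $A^+[x_i/x]$. So $c_i\in\rho^{-1}A^+[x_i/x]$.

Put $u=w-\sum c_i$. The expression $f(u)-f(w)+\sum f(c_i)$ is $p$ times a polynomial over $A$ of degree at most $p^e$ in $w$ and the $c_i$. So it lies in $A^+[1/x]$. Hence $f(u)\in A^+[1/x]$, and therefore $u\in A^+[1/x]$. By \eqref{eq.zero}, $[w]=0$.
\end{proof}

\begin{theorem}\label{thm.small}
In Setting \ref{set.A}, every small class in $M$ is zero.
\end{theorem}
\begin{proof}
We induct on $n$. If $n=0$, then $A^+$ is a valuation ring of rank one and $M=\ov K/A^+$, so the assertion is clear. In general, the map $M\to H^d_\m(A'^+)$ given by Proposition \ref{prop.descent} is injective and preserves smallness. So we may assume that $k$ is algebraically closed. Since $M$ is $p$-power torsion, Proposition \ref{prop.finite}(a) reduces us to proving that $\cN=0$.

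Let $\eta\in\cN$ and put $\varpi=p^{1/p^2}$. As $M$ is divisible, we may write $\eta=\varpi\eta_0$. Define
\[
\eta_{e+1}=\varpi^{p-1}F\eta_e .
\]
Inductively $\varpi\eta_e=F^e\eta\in\cN$. So $\eta_e$ is killed by $\varpi^2$, hence by $p^{1/p}$, and the recursion makes sense. Choose an admissible $g$ and a normal finite extension $S\subseteq\ov A_g$ with $\varpi\in S$ and $\eta_0\in H_S$. Then every $\eta_e$ is fixed by $\Gal(\ov K/\Frac S)$.

Moreover every $\eta_e$ lies in $M_g$. To see this, suppose $\xi\in M_g$ is killed by $p^{1/p}$. By Lemma \ref{lem.trace}(d), for each $\delta$ the class $g^\delta\xi$ lifts to an element of $H^d_\m(\ov A_g)$ killed by $p^{1/p}$. Such an element is $[w]$ with $w\in p^{-1/p}\ov A_g[1/x]$. So $g^{p\delta}F\xi=[w^p]$ comes from $H^n_\m(\ov A_g/p)$, and $F\xi\in M_g$.

Proposition \ref{prop.finite}(b) now gives a single $S'$ such that $F^e\eta=\varpi\eta_e\in H_{S'}\cap\cN$ for all $e$. This module has finite length by Lemma \ref{lem.length}. So some $F^e\eta$ is an $A$-linear combination of the earlier iterates, and $\eta=0$ by Lemma \ref{lem.eq}.
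\end{proof}

\subsection{Test ideals and closure operations}
Let $(R,\m)$ be a complete local domain of mixed characteristic and dimension $d$.

\begin{theorem}\label{thm.main}
For every big Cohen-Macaulay $R^+$-algebra $B$, the map $H^d_\m(R^+)\to H^d_\m(B)$ is injective. Hence $\tau_B(\omega_R)=\tau_+(\omega_R)$, and $\tau_B(R,\Delta)=\tau_+(R,\Delta)$ whenever these are defined.
\end{theorem}
\begin{proof}
Choose $A\subseteq R$ as in Setting \ref{set.A}. A nonzero kernel would contain a nonzero class killed by $p$. This contradicts Proposition \ref{prop.Bsmall} and Theorem \ref{thm.small}. The maps defining $\tau_B$ factor through $H^d_\m(R^+)$, so their kernels do not depend on $B$.
\end{proof}

\begin{corollary}\label{cor.smith}
The three conditions in Theorem B are equivalent, and the full extended plus closure of $I$ is $IR^+\cap R$.
\end{corollary}
\begin{proof}
Clearly (a) implies (b) and (c). The map $R^+/IR^+\to H^d_\m(R^+)$ is injective by Theorem \ref{thm.bhatt}, so (b) implies (a) by Theorem \ref{thm.main}.

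Assume (c). Following an idea of Gabber, put $B'=(\prod_j\wh{R^+})[1/c]$ with $c=(c_j)_j$. If $B'=\m B'$, then for some $l$ we would have $c_j^l\in\m R^+$ for all $j$. This contradicts $v(c_j)\to0$. Products and localization are exact, so $B'$ is a big Cohen-Macaulay $R^+$-algebra. Since $z\in IB'$, we get (a).

Finally, $I$ contains a power of $p$. So an element $z$ of its full extended plus closure satisfies $c^{1/p^j}z\in IR^+$ for some $c\ne0$ and all $j$, which is a case of (c).
\end{proof}

\begin{corollary}\label{cor.perturb}
Let $R$ be normal, and let $B$ be a big Cohen-Macaulay $R^+$-algebra.
\begin{enumerate}
\item If $\Delta\ge0$, $K_R+\Delta$ is $\bQ$-Cartier and $0\ne g\in R$, then $\tau_B(R,\Delta)=\tau_B(R,\Delta+\eps\Div g)$ for $0<\eps\ll1$.
\item If $R$ is $\bQ$-Gorenstein, then $R$ is a splinter if and only if it is perfectoid BCM-regular.
\end{enumerate}
\end{corollary}
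\begin{proof}
(a) The kernels of $f^{1/l}g^\eps:H^d_\m(R)\to H^d_\m(R^+)$ stabilize as $\eps\to0$, since $H^d_\m(R)$ is Artinian. By Theorem \ref{thm.small} their intersection is the kernel of $f^{1/l}$. Now apply Theorem \ref{thm.main}.

(b) Purity is tested on the injective hull of the residue field. So $R$ is a splinter if and only if $R\to\wh{R^+}$ is pure. By \cite[Theorem 6.12 and Proposition 6.14]{MS}, this is equivalent to $\tau_+(R,0)=R$. Apply Theorem \ref{thm.main} again.
\end{proof}

\section{Application: test ideals via a single alteration}\label{sec.app}

Let $(X,\Delta)$ be as in Theorem D. For a normal alteration $f:Y\to X$ on which $f^*(K_X+\Delta)$ is Cartier, put
\[
J_Y=\Tr\big(f_*\cO_Y(K_Y-f^*(K_X+\Delta))\big).
\]
These sheaves decrease as $Y$ grows. For $x\in X$ of residue characteristic $p$, let $R_x$ be the completion of $\cO_{X,x}$ at its maximal ideal. We quote three facts.
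\begin{itemize}
\item The coherent ideal $\tau=\tau(\cO_X,\Delta)$ restricts to the multiplier ideal on $X[1/p]$, and $\tau R_x=\tau_B(R_x,\Delta)$ for sufficiently large perfectoid $B$ \cite[Theorem B]{BMP24}.
\item We have $\bigcap_YJ_YR_x=\tau_+(R_x,\Delta)$ \cite[Corollary 4.13 and Proposition 4.29]{BMP23}.
\item If $Y[1/p]$ is regular, then $J_Y$ restricts to the multiplier ideal on $X[1/p]$ \cite[Section 8]{BST}.
\end{itemize}

\begin{theorem}\label{thm.alt}
We have $J_Y=\tau$ for all sufficiently large $Y$. If $X$ is $\bQ$-Gorenstein and $\Delta=0$, then the set of points at which $X$ is not a splinter is $V(p)\cap V(\tau)$.
\end{theorem}
\begin{proof}
Theorem \ref{thm.main} and the first two facts give $\bigcap_YJ_YR_x=\tau R_x$. Consider the cofinal family of $Y$ with $Y[1/p]$ regular. For these, $\tau\subseteq J_Y$, and $J_Y/\tau$ is supported on $V(p)$. Choose $Y$ with minimal support. If the support had a generic point $x$, then $J_YR_x/\tau R_x$ would have finite length. The intersection formula would then give a larger $Y'$ with $J_{Y'}R_x=\tau R_x$, contradicting minimality. So $J_Y=\tau$. Every larger alteration is dominated by a member of the family, so the equality holds for it too.

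Normal domains containing $\bQ$ are splinters, by the trace map. At a point $x$ of residue characteristic $p$, the excellent ring $\cO_{X,x}$ is a splinter if and only if $R_x$ is one \cite{DT}. By Corollary \ref{cor.perturb}(b), this holds if and only if $\tau R_x=R_x$.
\end{proof}

\end{document}
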